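\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\C}{\mathbf C}
\newcommand{\DD}{\mathbf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\per}{per}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\title{On the local circular law for non-Hermitian band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 15A15}
\keywords{Local circular law, Band matrices, Grassmann integrals}

\begin{document}

\begin{abstract}
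We prove the \emph{local} circular law for real or complex $N\times N$ random matrices with independent entries and an \emph{arbitrary} doubly stochastic variance profile bounded by $1/W$. In the bulk it holds on all scales above $W^{-1/2+\epsilon}$, which is optimal in this class. The profile needs no geometric structure, and $W$ may grow arbitrarily slowly with $N$. For periodic band matrices in one dimension, and for block band matrices in any dimension, the same scale is reached at the spectral edge. The entries are assumed to have four moments and a H\"older continuous law. The proof rests on positivity estimates for a Grassmann integral and uses no bound on small singular values.
\end{abstract}

\maketitle

\section{Introduction}

The circular law states that the eigenvalues $\lambda_1,\dots,\lambda_N$ of a large matrix $X$ with i.i.d.\ centred entries of variance $1/N$ fill the unit disk $\DD$ uniformly~\cite{Girko,Bai,TV}. Bourgade, Yau and Yin~\cite{BYY,Yin} showed that this remains true in disks of radius $N^{-1/2+\epsilon}$, just above the eigenvalue spacing. This \emph{local circular law} was extended in~\cite{AEK} to non-constant variances $s_{ij}=\E|X_{ij}|^2$, provided that all of them are comparable with $1/N$.

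\emph{Band matrices} are the basic models outside this mean field class. Here the variance in each row is spread over about $W\ll N$ entries. More generally, one considers any doubly stochastic matrix $S=(s_{ij})$ with $s_{ij}\le1/W$. In the Hermitian case the semicircle law is known in this generality on bulk intervals of length just above $1/W$, when $W$ is at least a small power of $N$~\cite{EKYY}. The natural non-Hermitian counterpart is the circular law on disks of \emph{area} just above $1/W$.

Even the global law turned out to be difficult. It was proved for $W\sim N$ in~\cite{CHNR}, and for various profiles with $W\ge N^{1-c}$ in~\cite{JJLO,Tik,Han1}. Han~\cite{Han2} reached the condition $W\to\infty$ for one dimensional bands. Very recently Han and Song~\cite[Theorem 1.1]{HS} obtained, by a second moment method, the global law for every doubly stochastic profile with $W\to\infty$, under a Dini condition on the entries. Theirs is the closest work to ours. Finer information is available for special Gaussian band models, on characteristic polynomials~\cite{SS} and on eigenvalue statistics~\cite{Han3}. To our knowledge, the circular law on the scale $W^{-1/2}$ has remained open for general profiles, and also for the usual periodic band matrix.

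The standard proof of a local law passes through the singular values of $X-z$ and meets two obstacles. The available lower bound on the least singular value is only $\exp(-N^{1+\epsilon}/W)$, see~\cite{Tik}. Moreover, the self-consistent equation for the resolvent has nearly unstable directions, see~\cite[Section 1.2]{Han1}. We avoid both by estimating the determinant directly. Theorem~\ref{thm:det} shows that for fixed $|z|<1$, with very high probability,
\begin{equation}\label{eq:intro1}
\frac1N\log|\det(X-z)|^2=|z|^2-1+\mathcal O\Bigl(\frac{W^\epsilon}{W}\Bigr).
\end{equation}
For a rescaled test function $f_{z_0,r}(z):=r^{-2}f((z-z_0)/r)$ supported in the bulk, this gives
\begin{equation}\label{eq:intro2}
\frac1N\sum_i f_{z_0,r}(\lambda_i)=\frac1\pi\int_{\DD}f_{z_0,r}(z)\dif^2z+\mathcal O\Bigl(\frac{W^\epsilon}{Wr^2}\Bigr).
\end{equation}
For $W=N$ the error is that of~\cite{BYY}.

Our proof uses a Grassmann integral, as does the work of Cipolloni, Erd\H{o}s and Schr\"oder~\cite{CES,CES0} on the shifted real Ginibre ensemble. They obtained a sharp lower tail bound for the least singular value in three steps: write a regularised quantity as a supersymmetric integral, average it exactly, and apply Markov's inequality. Their evaluation of the integral by superbosonization needs rotational invariance, which a general profile does not have. Our integral involves only the Grassmann variables. In this sector real and complex entries have the same average, and the integral can be estimated by positivity.

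To pass from averages to typical values we reveal the rows of $X$ one at a time and follow the conditional expectation of $|\det(X-z)|^2$. If this quantity were sensitive to a typical hidden row, then tiny, well chosen complex shifts of the hidden rows would increase it by a large factor. The Grassmann integral shows that no choice of shifts can raise it much above the value predicted by the circular law.

\subsection*{Notations and conventions}
We set $[N]:=\{1,\dots,N\}$, $a_+:=\max\{a,0\}$ and $0^0:=1$. Constants $C$, and those implicit in $\lesssim$, depend only on the parameters $K,\gamma$ in~\eqref{eq:xi}; constants $C_\epsilon$ may also depend on $\epsilon$. The maximum $\vee$ and inequalities between vectors are taken entrywise.

\section{Main results}

Let $X_{ij}=\sqrt{s_{ij}}\,\xi_{ij}$ for $i,j\in[N]$. The variances satisfy, for some $W\ge2$,
\begin{equation}\label{eq:S}
0\le s_{ij}\le\frac1W,\qquad \sum_js_{ij}=\sum_is_{ij}=1 .
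\end{equation}
In particular $W\le N$. The $\xi_{ij}$ are independent real or complex random variables such that, for some $K\ge1$ and $\gamma\in(0,1]$,
\begin{equation}\label{eq:xi}
\E\xi_{ij}=0,\quad \E|\xi_{ij}|^2=1,\quad \E|\xi_{ij}|^4\le K,\quad
\sup_{w\in\C}\Prob(|\xi_{ij}-w|\le t)\le Kt^\gamma\quad(t>0).
\end{equation}
The last condition holds for any bounded density on the line or in the plane, and also for uniform random phases.

\subsection{Tail estimates for the determinant of $X-z$}
Put $\delta:=(1-|z|^2)_+$, and let $V(z):=|z|^2-1$ for $|z|\le1$ and $V(z):=\log|z|^2$ for $|z|>1$. For $J\subset[N]$ define, with the convention $0/0=0$,
\[
y_j(J):=\sum_{i\in J}s_{ij},\qquad
\Gamma:=\frac1N\max_{J\subset[N]}\sum_{i\in J}\max_j\frac{s_{ij}}{y_j(J)} .
\]
Our control parameter is
\[
\Psi(z):=\frac1W+\min\Bigl\{\frac1{W(\delta+W^{-1/3})},\ \Gamma\Bigr\}.
\]
For every profile, $\Psi$ is of order $1/W$ in the bulk and at most $2W^{-2/3}$ everywhere. The quantity $\Gamma$ serves only to improve the estimate outside the bulk.

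\begin{theorem}\label{thm:det}
Assume~\eqref{eq:S} and~\eqref{eq:xi}, and let $\epsilon\in(0,1)$. Then, uniformly in $z\in\C$ and $t\ge0$,
\begin{equation}\label{eq:det}
\Prob\Bigl(\bigl|\log|\det(X-z)|^2-NV(z)\bigr|>C_\epsilon\bigl(W^\epsilon N\Psi(z)+t\bigr)\Bigr)\le e^{-t}.
\end{equation}
\end{theorem}

The bulk error is optimal up to the factor $W^\epsilon$. Indeed, let $X$ be block diagonal with $N/W$ independent real Ginibre blocks. The squared determinant of a block has the law of $\prod_{k\le W}(\chi^2_k/W)$, with independent chi-square factors. Hence $\E\log|\det X|^2=NV(0)-\frac NW(\frac12\log W+\mathcal O(1))$.

\begin{remark}
Some regularity of the entries is necessary in this generality, cf.~\cite[Remark 1.7]{HS}. Let $X$ be a cyclic block shift with $W\times W$ blocks of independent signs, where $W$ is even. Two consecutive blocks have product zero with probability at least $4^{-W^2}$. If $N/W\gg4^{W^2}$, then $X$ is nilpotent with probability tending to one.
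\end{remark}

For a general profile we do not reach the error $1/W$ at the edge, although we expect it to hold.

\begin{conjecture}\label{conj}
The bound~\eqref{eq:det} holds for all $z$ with $\Psi(z)$ replaced by $1/W$.
\end{conjecture}

\subsection{Local circular law for $X$}
Since~\eqref{eq:det} controls the whole tail, it can be integrated over the shift $z$.

\begin{theorem}\label{thm:local}
Assume~\eqref{eq:S} and~\eqref{eq:xi}. Let $\epsilon\in(0,1)$, $t\ge0$ and $f\in C_c^2(\C)$. Then with probability at least $1-2e^{-t}$,
\begin{equation}\label{eq:local}
\Bigl|\frac1N\sum_if(\lambda_i)-\frac1\pi\int_\DD f(z)\dif^2z\Bigr|
\le C_\epsilon\|\Delta f\|_{L^1}\Bigl(W^\epsilon\sup_{\operatorname{supp}f}\Psi+\frac tN\Bigr).
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item[(i)] We have $\|\Delta f_{z_0,r}\|_{L^1}=r^{-2}\|\Delta f\|_{L^1}$ and $N^{\epsilon-1}\le W^{\epsilon-1}$. Thus~\eqref{eq:intro2} holds with probability at least $1-2\exp(-N^\epsilon)$. At the edge the theorem applies, for every profile, on scales $r\ge W^{-1/3+\epsilon}$.
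\item[(ii)] The scale $W^{-1/2}$ cannot be lowered under our assumptions. In the block diagonal example a fraction of order $W^{-1/2}$ of the eigenvalues lies, on average, on the real segment $[-\frac12,\frac12]$, see~\cite{EKS}. Some disk of radius $r\ll W^{-1/2}$ therefore carries an expected fraction $\gtrsim rW^{-1/2}\gg r^2$. This is the real axis effect of~\cite{CES}, with $W$ in place of $N$.
\item[(iii)] By Borel--Cantelli, the global circular law holds almost surely whenever $W\to\infty$.
\end{enumerate}
\end{remark}

\subsection{Implications for band matrices}
For the most common band models $\Gamma$ is small enough to confirm Conjecture~\ref{conj}.

\begin{corollary}\label{cor}
Assume~\eqref{eq:S}, \eqref{eq:xi} and one of the following conditions.
\begin{enumerate}
\item[(a)] $W=2\ell+1$, and $s_{ij}=1/W$ whenever the cyclic distance of $i$ and $j$ is at most $\ell$.
\item[(b)] For some constant $L$ the columns split into at most $LN/W$ classes, such that $s_{ij}\le Ls_{ij'}$ for all $i$ whenever $j,j'$ are in the same class.
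\end{enumerate}
Then Theorems~\ref{thm:det} and~\ref{thm:local} hold with $1/W$ in place of $\Psi$, with constants depending also on $L$ in case (b). In particular~\eqref{eq:intro2} holds for every $z_0\in\C$.
\end{corollary}

Condition (b) covers all profiles that are constant on blocks of size comparable with $W$. It also covers $s_{ij}\propto e^{-|i-j|/\ell}$ and $s_{ij}\propto(1+|i-j|/\ell)^{-p}$, $p>d$, on a $d$-dimensional discrete torus of side at least $\ell$, with $W\sim\ell^d$.

\begin{proof}
It suffices to bound $\Gamma$ by a multiple of $W^{-1}\log W$ and to adjust $\epsilon$. Fix $J$. In case (a), cut the cycle into at most $3N/W$ arcs of at most $\ell+1$ points. Let $i$ be the $m$-th of the $M$ points of $J$ in an arc. A window $[j-\ell,j+\ell]$ containing $i$ contains $[i-\ell,i]$ or $[i,i+\ell]$, so $s_{ij}/y_j(J)\le1/m+1/(M+1-m)$. Each arc thus contributes at most $2(1+\log W)$ to $N\Gamma$.

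In case (b), fix a column $j'$ in a class. For all $j$ in this class $s_{ij}/y_j(J)\le L^2s_{ij'}/y_{j'}(J)$, and the right side sums over $i\in J$ to at most $L^2$. Hence $\Gamma\le L^3/W$.
\end{proof}

\section{Proof of Theorem~\ref{thm:det}}

Fix $z$ and write $x:=|z|^2$, $V=V(z)$, $\Psi=\Psi(z)$. Let $r_i$ be the $i$-th row of $X-z$. For $U\subset[N]$ let $\E_U$ be the expectation over the rows indexed by $U$, which we call \emph{hidden}, and set
\[
Z_U:=\E_U|\det(X-z)|^2 .
\]
Thus $Z_{[N]}$ is deterministic, while $Z_\emptyset$ is the quantity we want to estimate.

We first represent $Z_U$ as a Grassmann integral. Let $\chi_j,\overline\chi_j$, $j\in[N]$, be $2N$ anticommuting generators. For $v\in\C^N$ put
\[
q(v):=\Bigl(\sum_j\overline v_j\overline\chi_j\Bigr)\Bigl(\sum_jv_j\chi_j\Bigr),\qquad
n_j:=q(e_j),\qquad \omega_i:=\sum_js_{ij}n_j .
\]
These elements commute with each other, and $n_j^2=0$. The Berezin integral $\int A$ is the coefficient of $n_1\cdots n_N$ in $A$. A linear substitution of the generators multiplies this top monomial by its determinant, so
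\begin{equation}\label{eq:ber}
\int q(v_1)\cdots q(v_N)=|\det(v_1,\dots,v_N)|^2 .
\end{equation}
For real and complex entries alike, $\E q(r_i)=xn_i+\omega_i$. By independence of the rows,
\begin{equation}\label{eq:ZU}
Z_U=\int\prod_{i\notin U}q(r_i)\prod_{i\in U}(xn_i+\omega_i).
\end{equation}
For $U=[N]$ this is the identity $Z_{[N]}=\per(xI+S)$, which goes back to Godsil and Gutman~\cite{GG}.

\begin{lemma}\label{lem:lower}
We have $Z_{[N]}\ge e^{NV}$.
\end{lemma}

\begin{proof}
For $x\ge1$ use $\per(xI+S)\ge x^N$. For $x<1$ we use Gurvits' form~\cite{Gur,GS} of Schrijver's inequality~\cite{Sch}. It states that if $B$ has non-negative entries and $P$ is doubly stochastic with support contained in that of $B$, then
\[
\per B\ge\prod_{i,j:\,P_{ij}>0}(B_{ij}/P_{ij})^{P_{ij}}(1-P_{ij})^{1-P_{ij}} .
\]
Take $B=xI+S$ and $P=xI+\delta S$. Fix $i$ and let $p:=1-P_{ii}=\delta(1-s_{ii})$. Since $B_{ii}\ge P_{ii}$ and $(1-u)^{1-u}\ge e^{-u}$ on $[0,1]$, row $i$ contributes at least
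\[
p^p\delta^{-p}e^{-p}=(1-s_{ii})^{\delta(1-s_{ii})}e^{-p}\ge e^{-\delta}=e^V.\qedhere
\]
\end{proof}

Next we describe the effect of revealing one row. Let $\cH_i$ be the subspace of $L^2$ with orthonormal basis $1,\xi_{i1},\dots,\xi_{iN}$. With the rows outside $U$ fixed, $F:=\det(X-z)$ belongs to $\cH_U:=\bigotimes_{i\in U}\cH_i$, and $\|F\|^2=Z_U$. For $i\in U$ write $F=F_{i0}+\sum_{j\ge1}\xi_{ij}F_{ij}$ with $F_{ij}\in\cH_{U\setminus\{i\}}$. Then
\[
Z_U=\sum_{j\ge0}\|F_{ij}\|^2,\qquad Z_{U\setminus\{i\}}=\Bigl\|F_{i0}+\sum_{j\ge1}\xi_{ij}F_{ij}\Bigr\|^2 .
\]
When $Z_U>0$, we define the \emph{sensitivity} to row $i$ by
\begin{equation}\label{eq:rho}
\varrho_i(U):=\frac1{Z_U}\max_{h\in\C^N,\ \|h\|=1}\Bigl\|\sum_{j\ge1}h_jF_{ij}\Bigr\|^2\in[0,1].
\end{equation}
It depends only on the rows outside $U$. The next lemma is the only place where the last two conditions in~\eqref{eq:xi} are used. It is proved in Appendix~\ref{app:row}.

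\begin{lemma}\label{lem:row}
Let $\alpha:=\gamma/20$. There is $C_0=C_0(K,\gamma)$ such that, whenever $Z_U>0$ and $i\in U$,
\[
\E_{\{i\}}\bigl(Z_{U\setminus\{i\}}/Z_U\bigr)^{-\alpha}\le1+C_0\varrho_i(U).
\]
\end{lemma}

To bound the sensitivities we shift the hidden rows. Fix $\Theta\ge1$, and let $\zeta_i$ be standard complex Gaussians, independent of each other and of $X$. Given unit vectors $h=(h_i)_{i\in U}$ in $\C^N$, replace $\xi_{ij}$ by $\xi_{ij}+\sqrt\Theta\,\zeta_ih_{ij}$ for $i\in U$. Let $Z_U(h)$ be the mean square of the new determinant with respect to the hidden rows and the $\zeta_i$. As in~\eqref{eq:ZU},
\begin{equation}\label{eq:ZUh}
Z_U(h)=\int\prod_{i\notin U}q(r_i)\prod_{i\in U}\bigl(xn_i+\omega_i+q(w_i)\bigr),\qquad
w_{ij}:=\sqrt{\Theta s_{ij}}\,h_{ij}.
\end{equation}
Set $Z_U^*:=\max_hZ_U(h)$. The maximiser may depend on the revealed rows.

\begin{lemma}\label{lem:shift}
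If $Z_U>0$, then $\log(1+\Theta)\sum_{i\in U}\varrho_i(U)\le\log(Z_U^*/Z_U)$.
\end{lemma}

\begin{proof}
Let $h_i$ attain the maximum in~\eqref{eq:rho}. The shift sends $c_0+\sum_{j\ge1}c_j\xi_{ij}\in\cH_i$ to a function of squared norm $\sum_{j\ge0}|c_j|^2+\Theta|\sum_{j\ge1}c_jh_{ij}|^2$. This is the quadratic form of $1+\Theta\Pi_i$, where $\Pi_i$ is the orthogonal projection onto $\sum_j\overline h_{ij}\xi_{ij}$. The $\Pi_i$ act on different tensor factors, and $\langle F,\Pi_iF\rangle=\varrho_i(U)Z_U$. By Jensen's inequality for the spectral measure of $\sum_i\Pi_i$,
\[
Z_U(h)=\Bigl\langle F,\prod_{i\in U}(1+\Theta\Pi_i)F\Bigr\rangle
=\bigl\langle F,(1+\Theta)^{\sum_i\Pi_i}F\bigr\rangle\ge Z_U(1+\Theta)^{\sum_i\varrho_i(U)}.\qedhere
\]
\end{proof}

The main estimate is the following upper bound, which nearly matches Lemma~\ref{lem:lower}.

\begin{proposition}\label{prop:upper}
Let $\tau\in(0,1]$, and let $U$ contain each index with probability $\tau$, independently of the other indices and of $X$. Then
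\[
\log\E Z_U^*\le NV+\cR,\qquad \cR:=C\Theta^2N\Psi\log W .
\]
\end{proposition}

Its proof uses an order on the Grassmann algebra. Let $\cP$ be the cone of non-negative combinations of products $q(v_1)\cdots q(v_m)$, $m\ge0$. It is closed under multiplication, and $\int$ is non-negative on it by~\eqref{eq:ber}. For even elements $A,B$ write $A\preceq B$ if $\int AR\le\int BR$ for all $R\in\cP$. This relation is preserved by sums and by multiplication with elements of $\cP$. For $u\ge0$ and $y\in[0,\infty)^N$ define
\[
g(u):=u+\frac{2+\log(1+Wu)}W,\qquad \cE(y):=\prod_j\bigl(1+g(y_j)n_j\bigr)\in\cP .
\]
The Gaussian weight $\cE$ absorbs the factors $\omega_i$ and $q(w_i)$ in~\eqref{eq:ZUh}. Part (b) below is a Grassmann version of the inductive step in the permanent bound of Huber and Law~\cite{HL}.

\begin{lemma}\label{lem:rules}
Let $s_i$ denote the $i$-th row of $S$. Then
\begin{enumerate}
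\item[(a)] $1\preceq\cE(y)\preceq\cE(y')$ for $0\le y\le y'$;
\item[(b)] $\omega_i\,\cE(y)\preceq e^{-1}\cE(y+s_i)$;
\item[(c)] $q(w)\,\cE(y)\preceq\bigl(\sum_j|w_j|^2/g(y_j)\bigr)\cE(y)$ for all $w\in\C^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) it suffices to compare the coefficients of $\prod_{j\in L}n_j$ for each $L\subset[N]$. Then (a) is clear. For $0\le s\le1/W$ we have $s/g(u)\le1/2$, and therefore
\[
g(u)e^{s/g(u)}\le g(u)+s+\frac{s^2}{g(u)}\le g(u)+s+\frac s{2+Wu}\le g(u+s).
\]
The coefficient on the left of (b) is $a\prod_{j\in L}g(y_j)$, with $a=\sum_{j\in L}s_{ij}/g(y_j)$. Since $a\le e^{a-1}$, it is at most $e^{-1}\prod_{j\in L}g(y_j+s_{ij})$.

For (c), by~\eqref{eq:ber} and the Cauchy--Binet formula, $\int\cE(y)q(v_1)\cdots q(v_m)$ equals $\prod_jg(y_j)$ times the Gram determinant of $v_1,\dots,v_m$ in the scalar product $\sum_j\overline u_jv_j/g(y_j)$. Appending a vector multiplies a Gram determinant by at most the squared norm of that vector.
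\end{proof}

These rules will reduce $\E Z_U^*$ to a sum over subsets. We estimate this sum with two lemmas, proved in Appendix~\ref{app:sum}. Let $\eta:=(2+\log(1+2W))/W$, so that $u\le g(u)\le u+\eta$ on $[0,2]$.

\begin{lemma}\label{lem:sum}
Let $\beta\ge0$. Let $\psi\colon[0,1]\to[0,\infty)$ be non-increasing, with $y+2\psi(y)$ non-decreasing. Then
\[
\Sigma(\beta,\psi):=\sum_{J\subset[N]}x^{N-|J|}e^{-(1-\beta)|J|}\prod_{j\in J}\bigl[y_j(J)+\eta+\psi(y_j(J))\bigr]
\]
satisfies
\[
\frac1N\log\Sigma(\beta,\psi)\le V+6\eta+\max_{0\le y\le1}\Bigl[\beta y-\frac{(y-\delta)^2}4+6\psi(y)\Bigr].
\]
\end{lemma}

\begin{lemma}\label{lem:subset}
Let $U$ be as in Proposition~\ref{prop:upper}, let $\delta>0$ and $\theta:=\tau\delta^2/256$. For fixed $J\subset[N]$ put
\[
\Phi(U):=\frac{4\theta}\delta\,\#\bigl\{j:\ y_j(J)\ge\delta/4,\ y_j(J\cap U)<\theta\bigr\}.
\]
Then $\E e^{\Phi(U)}\le e^{N/W}$.
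\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
First fix $U$ and a number $\theta\in[0,1]$. In~\eqref{eq:ZUh} expand
\[
\prod_{i\in U}\bigl(xn_i+\omega_i+q(w_i)\bigr)=\sum_{I\subset J_0\subset U}\ \prod_{i\in U\setminus J_0}(xn_i)\prod_{i\in I}q(w_i)\prod_{i\in J_0\setminus I}\omega_i .
\]
Let $m_i(J_0):=\max_js_{ij}/g(y_j(J_0)\vee\theta)$. By parts (a) and (b) of Lemma~\ref{lem:rules}, and then by part (c),
\begin{align*}
\prod_{i\in I}q(w_i)\prod_{i\in J_0\setminus I}\omega_i
&\preceq e^{|I|-|J_0|}\,\cE(y(J_0)\vee\theta)\prod_{i\in I}q(w_i)\\
&\preceq e^{-|J_0|}\,\cE(y(J_0)\vee\theta)\prod_{i\in I}\bigl(e\Theta m_i(J_0)\bigr).
\end{align*}
The right side does not involve $h$. Summing over $I$ and $J_0$ gives
\[
Z_U^*\le\sum_{J_0\subset U}e^{-|J_0|}\prod_{i\in J_0}\bigl(1+e\Theta m_i(J_0)\bigr)\int\cE(y(J_0)\vee\theta)\prod_{i\in U\setminus J_0}(xn_i)\prod_{i\notin U}q(r_i).
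\]
Now we average over the revealed rows, which replaces $q(r_i)$ by $xn_i+\omega_i$. Expand again, let $J_1\subset[N]\setminus U$ be the set where $\omega_i$ is chosen, and put $J:=J_0\cup J_1$. Applying (b) to each $i\in J_1$ produces the factor $e^{-|J_1|}$ and changes the argument of $\cE$ to $y(J)+(\theta-y(J_0))_+$. Since $\int\cE(y)\prod_{i\notin J}n_i=\prod_{j\in J}g(y_j)$, we obtain
\begin{equation}\label{eq:master}
\begin{split}
\E[Z_U^*\mid U]\le\sum_{J\subset[N]}&x^{N-|J|}e^{-|J|}\prod_{i\in J\cap U}\bigl(1+e\Theta m_i(J\cap U)\bigr)\\
&\times\prod_{j\in J}\bigl[y_j(J)+\eta+\theta\,\mathbf 1\{y_j(J\cap U)<\theta\}\bigr].
\end{split}
\end{equation}
We use this bound with three choices of $\theta$.

\emph{(1) Arbitrary $\delta$.} Take $\theta=0$. Then $\sum_{i\in J\cap U}m_i(J\cap U)\le N\Gamma$, so $\E Z_U^*\le e^{e\Theta N\Gamma}\Sigma(0,0)$. By Lemma~\ref{lem:sum},
\[
N^{-1}\log\E Z_U^*\le V+6\eta+e\Theta\Gamma .
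\]

\emph{(2) $\delta<W^{-1/3}$.} Take $\theta=W^{-2/3}$. Since $m_i\le1/(W\theta)$, the right side of~\eqref{eq:master} is at most $\Sigma(\beta,\psi)$ with $\beta=e\Theta W^{-1/3}$ and $\psi\equiv\theta$. Hence
\[
N^{-1}\log\E Z_U^*\le V+6\eta+\beta\delta+\beta^2+6\theta\le V+6\eta+C\Theta^2W^{-2/3}.
\]

\emph{(3) $\delta\ge W^{-1/3}$.} Take $\theta=\tau\delta^2/256$ and $\psi(y)=2\theta(1-2y/\delta)_+$. This $\psi$ is admissible in Lemma~\ref{lem:sum} because $8\theta\le\delta$. The first product in~\eqref{eq:master} is at most $(1+e\Theta/(W\theta))^{|J\cap U|}$. This is an increasing function of $U$, with mean at most $e^{\beta|J|}$ for
\[
\beta:=\frac{e\Theta\tau}{W\theta}=\frac{256e\Theta}{W\delta^2}.
\]
As $\psi\ge\theta$ on $[0,\delta/4]$, the second product is at most $e^{\Phi(U)}\prod_{j\in J}[y_j(J)+\eta+\psi(y_j(J))]$, and $\Phi$ is decreasing in $U$. By Harris' inequality, an increasing and a decreasing function of independent variables are negatively correlated. Together with Lemma~\ref{lem:subset} this gives $\E Z_U^*\le e^{N/W}\Sigma(\beta,\psi)$.

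Where $\psi(y)\ne0$ we have $y<\delta/2$, and so $\psi(y)\le\delta^2/128\le(y-\delta)^2/32$. The maximum in Lemma~\ref{lem:sum} is thus at most $\beta\delta+4\beta^2$. Using $W\delta^3\ge1$, we get
\[
N^{-1}\log\E Z_U^*\le V+6\eta+\frac1W+\frac{C\Theta^2}{W\delta}.
\]
Since $\eta\lesssim W^{-1}\log W$, the three bounds together prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Choose $\Theta=W^{\epsilon/3}$, so that $\cR\le C_\epsilon W^\epsilon N\Psi$. Let $[N]=U_N\supset\dots\supset U_0=\emptyset$ be obtained by removing the indices in uniformly random order, independently of $X$. Let $\mathcal F_k$ be generated by $U_N,\dots,U_k$ and the rows outside $U_k$. By Lemmas~\ref{lem:lower} and~\ref{lem:row}, all $Z_{U_k}$ are almost surely positive. Set
\[
D_k:=NV-\log Z_{U_k},\qquad \Lambda_k:=\frac1k\sum_{i\in U_k}\varrho_i(U_k)\le1\quad(k\ge1).
\]
We have $D_N\le0$, and we must bound $|D_0|$.

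By Lemma~\ref{lem:row}, $\E[e^{\alpha(D_{k-1}-D_k)}\mid\mathcal F_k]\le e^{C_0\Lambda_k}$. Thus $\exp(\alpha D_k-C_0\sum_{l>k}\Lambda_l)$ is a positive supermartingale as $k$ decreases, with initial value at most one. By the maximal inequality, outside an event of probability at most $e^{-t}$,
\begin{equation}\label{eq:ev1}
\alpha D_k\le t+C_0\sum_{l>k}\Lambda_l\qquad(0\le k\le N).
\end{equation}
The law of $U_k$ is that of the set $U$ in Proposition~\ref{prop:upper} with $\tau=k/N$, conditioned on $|U|=k$. This is the most likely value of $|U|$, so it has probability at least $1/(N+1)$. By Markov's inequality, outside an event of probability at most $N(N+1)e^{-t}$,
\begin{equation}\label{eq:ev2}
\log Z_{U_k}^*\le NV+\cR+t\qquad(1\le k\le N).
\end{equation}

Assume~\eqref{eq:ev1} and~\eqref{eq:ev2}, and put $Y_k:=\cR+t+\alpha^{-1}(t+C_0\sum_{l>k}\Lambda_l)$. Lemma~\ref{lem:shift} gives
\[
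k\Lambda_k\log(1+\Theta)\le D_k+\cR+t\le Y_k ,
\]
and hence
\[
Y_{k-1}=Y_k+\frac{C_0}\alpha\Lambda_k\le Y_k\Bigl(1+\frac{3C_0}{\alpha\epsilon k\log W}\Bigr).
\]
We iterate this down to $k_0:=\lceil N/W\rceil\le2N/W$. Since $\sum_{k_0<k\le N}1/k\le\log W$, we find $Y_{k_0}\le e^{3C_0/(\alpha\epsilon)}Y_N$. For the last $k_0$ steps we use $\Lambda_k\le1$. Altogether,
\[
D_0\le Y_0\le Y_{k_0}+C_0k_0/\alpha\le C_\epsilon(W^\epsilon N\Psi+t).
\]

In the other direction, $\E Z_\emptyset=Z_{[N]}\le Z_{[N]}^*\le e^{NV+\cR}$, by Lemma~\ref{lem:shift} and by Proposition~\ref{prop:upper} with $\tau=1$. So $-D_0\le\cR+t$ outside an event of probability at most $e^{-t}$. The three exceptional events have total probability at most $(N+1)^2e^{-t}$. Finally, replace $t$ by $t+2\log(N+1)$. This changes only the constant, because $\log(N+1)\le C_\epsilon N^\epsilon\le C_\epsilon W^\epsilon N/W$.
\end{proof}

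\section{Proof of Theorem~\ref{thm:local}}

Let $D(z):=NV(z)-\log|\det(X-z)|^2$. In the sense of distributions, $\Delta\log|z|^2$ is $4\pi$ times the point mass at the origin, and $\Delta V=4\cdot\mathbf 1_\DD$. This gives Girko's identity
\begin{equation}\label{eq:girko}
\frac1N\sum_if(\lambda_i)-\frac1\pi\int_\DD f(z)\dif^2z=-\frac1{4\pi N}\int_\C\Delta f(z)D(z)\dif^2z .
\end{equation}
With $C_\epsilon$ from Theorem~\ref{thm:det}, set $T(z):=(|D(z)|/C_\epsilon-W^\epsilon N\Psi(z))_+$. Then $\Prob(T(z)>t)\le e^{-t}$ for all $t\ge0$, so $\E e^{T(z)/2}\le2$.

We may assume $f\ne0$. Let $\mu$ be the probability measure with density $|\Delta f|/\|\Delta f\|_{L^1}$. By Jensen's inequality and Fubini's theorem, $\E\exp(\frac12\int T\dif\mu)\le2$. Hence $\int T\dif\mu\le2t$ with probability at least $1-2e^{-t}$. On this event,
\[
\int|D|\dif\mu\le C_\epsilon\Bigl(W^\epsilon N\sup_{\operatorname{supp}f}\Psi+2t\Bigr),
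\]
and~\eqref{eq:local} follows from~\eqref{eq:girko}. \qed

\appendix

\section{Proof of Lemma~\ref{lem:row}}\label{app:row}

Write $\varrho=\varrho_i(U)$, $\xi_j=\xi_{ij}$, $\xi_0=1$ and $c_{jl}=\langle F_{ij},F_{il}\rangle/Z_U$. Then
\[
Q:=\frac{Z_{U\setminus\{i\}}}{Z_U}=Q_1+Q_2,\qquad Q_1:=\sum_{j\ge0}c_{jj}|\xi_j|^2,\qquad Q_2:=2\operatorname{Re}\sum_{0\le j<l}c_{jl}\overline\xi_j\xi_l .
\]
Here $\E Q_1=1$ and $\E Q_2=0$. If $\varrho=0$, then $Q=1$, so we assume $\varrho>0$.

\emph{Concentration.} By~\eqref{eq:rho} and duality, $\sum_{l\ge1}|c_{jl}|^2\le\varrho c_{jj}$ for every $j\ge0$. Therefore
\begin{equation}\label{eq:HS}
\sum_{j\ge0}\sum_{l\ge1}|c_{jl}|^2\le\varrho .
\end{equation}
Burkholder's inequality gives $\|\sum_ld_l\|_{L^4}^2\lesssim\sum_l\|d_l\|_{L^4}^2$ for martingale differences $d_l$. We apply it to the sum over $l$ in $Q_2$, and then to the inner sum over $j<l$. With~\eqref{eq:HS} this yields $\E Q_2^4\lesssim\varrho^2$.

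Also $\operatorname{Var}Q_1\le K\varrho$ by~\eqref{eq:HS}. The inequality $e^{-a}\le1-a+a^2/2$ for $a\ge0$ implies $\E e^{-u(Q_1-1)}\le e^{K\varrho u^2/2}$ for $u\ge0$, and so $\Prob(Q_1\le3/4)\le e^{-1/(32K\varrho)}$. We conclude that
\begin{equation}\label{eq:conc}
\E(Q-1)^2\lesssim\varrho,\qquad \Prob(Q<1/2)\lesssim\varrho^2 .
\end{equation}

\emph{Negative moments.} Let $A=\sum_{j\ge0}a_j\xi_j$ with $\sum_{j\ge0}|a_j|^2=1$. We claim that $\Prob(|A|\le t)\lesssim t^{\gamma/4}$. It suffices to treat $t\le1/16$. Put $m:=\max_{j\ge1}|a_j|$ and $\sigma^2:=\sum_{j\ge1}|a_j|^2$.
\begin{itemize}
\item If $m\ge\sqrt t$, condition on all variables except one with $|a_j|=m$. By~\eqref{eq:xi} the probability is at most $Kt^{\gamma/2}$.
\item If $\sigma\le t^{1/4}$, then $|a_0|\ge t+1/2$. Chebyshev's inequality gives the bound $4\sqrt t$.
\item Otherwise, the real or the imaginary part of $A$ has variance at least $\sigma^2/2$. The Berry--Esseen theorem for this part gives the bound $C(t+m)/\sigma\lesssim t^{1/4}$.
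\end{itemize}
This proves the claim. Since $4\alpha<\gamma/4$, it follows that $\E|A|^{-4\alpha}\lesssim1$. Expanding in an orthonormal basis of $\cH_{U\setminus\{i\}}$ shows that $Q$ is a convex combination of variables of the form $|A|^2$. By convexity, $\E Q^{-2\alpha}\lesssim1$.

\emph{Conclusion.} For all $u>0$,
\[
u^{-\alpha}\le1-\alpha(u-1)+C(u-1)^2+u^{-\alpha}\mathbf 1\{u<1/2\}.
\]
Put $u=Q$ and take expectations. By the Cauchy--Schwarz inequality and~\eqref{eq:conc},
\[
\E Q^{-\alpha}\le1+C\varrho+\bigl(\E Q^{-2\alpha}\bigr)^{1/2}\Prob(Q<1/2)^{1/2}\le1+C_0\varrho .
\]
This proves the lemma. \qed

\section{Proofs of Lemmas~\ref{lem:sum} and~\ref{lem:subset}}\label{app:sum}

Both proofs use that, by~\eqref{eq:S}, $0\le y_j(J)\le1$ and $\sum_jy_j(J)=|J|$. In the first proof we compare the terms of $\Sigma$ with the probabilities of the outcomes of a growth process. The link between linear thresholds and random forests that it uses appears in the work of Kempe, Kleinberg and Tardos~\cite{KKT}.

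\begin{proof}[Proof of Lemma~\ref{lem:sum}]
Let $a(y):=y+2\eta+2\psi(y)$ and $\phi(y):=a(y)/(x+a(y))$. By the assumptions on $\psi$, the function $\phi$ is non-decreasing and $\phi(y)/(y+2\eta)$ is non-increasing. Let $u_1,\dots,u_N$ be independent and uniform on $[0,1]$. The sets
\[
G_0:=\emptyset,\qquad G_{m+1}:=\{j:\ u_j\le\phi(y_j(G_m))\}
\]
increase to a limit $G_\infty$.

Fix $J$ and abbreviate $y_j=y_j(J)$. Let $\Omega_J$ be the event that $u_j\le\phi(y_j)$ holds exactly for $j\in J$. Then
\[
\Prob(\Omega_J)=\frac{x^{N-|J|}\prod_{j\in J}a(y_j)}{\prod_{j=1}^N(x+a(y_j))}.
\]
If this vanishes, so does the term of $\Sigma$ indexed by $J$. Otherwise condition on $\Omega_J$. The variables $u_j':=u_j/\phi(y_j)$, $j\in J$, are then independent and uniform on $[0,1]$. Define
\[
I_0:=\emptyset,\qquad I_{m+1}:=\Bigl\{j\in J:\ u_j'\le\frac{y_j(I_m)+2\eta}{y_j+2\eta}\Bigr\}.
\]
The two monotonicity properties of $\phi$ give $I_m\subset G_m\subset J$ by induction. So $G_\infty=J$ whenever the $I_m$ exhaust $J$.

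Let $J=L_1\cup\dots\cup L_p$ be an ordered partition into non-empty sets. The event that $I_m\setminus I_{m-1}=L_m$ for all $m\le p$ says precisely that each $u_j'$ lies in a certain interval. Its length is $2\eta/(y_j+2\eta)$ for $j\in L_1$, and $y_j(L_{m-1})/(y_j+2\eta)$ for $j\in L_m$ with $m\ge2$. The product of the numerators is the total weight of the rooted forests on $J$ with generations $L_1,\dots,L_p$. Here a root has weight $2\eta$, and a vertex $j$ with parent $i$ has weight $s_{ij}$. Summing over partitions and applying the directed matrix-tree theorem, we get
\[
\Prob(G_\infty=J\mid\Omega_J)\ge\Xi(2\eta),\qquad \Xi(t):=\frac{\det\cL_t}{\prod_{j\in J}(y_j+t)},
\]
where $(\cL_t)_{ji}:=(y_j+t)\mathbf 1\{i=j\}-s_{ij}$ for $i,j\in J$.

The matrix $\cL_t$ has row sums $t$ and non-positive off-diagonal entries. Its inverse thus has non-negative entries and row sums $1/t$. The diagonal entries of the identity $\cL_t^{-1}\cL_t=I$ give
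\[
(y_j+t)(\cL_t^{-1})_{jj}=1+\sum_{l\in J}(\cL_t^{-1})_{jl}s_{jl}\le1+\frac1{Wt}.
\]
Hence $(\log\Xi)'(t)\le\sum_{j\in J}[Wt(y_j+t)]^{-1}$, and $\Xi(t)\to1$ as $t\to\infty$. For $y\in[0,1]$, with the value at $y=0$ defined by continuity,
\[
\int_{2\eta}^\infty\frac{\mathrm dt}{Wt(y+t)}=\frac{\log(1+y/(2\eta))}{Wy}\le\frac{1+\log(1+y/(2\eta))}{W(y+2\eta)}\le\frac\eta{y+2\eta}.
\]
It follows that $\Xi(2\eta)\ge\prod_{j\in J}(1-\eta/(y_j+2\eta))$. Moreover, $a(y)(1-\eta/(y+2\eta))\ge y+\eta+\psi(y)$. We have shown that
\[
x^{N-|J|}\prod_{j\in J}[y_j+\eta+\psi(y_j)]\le\Prob(G_\infty=J)\prod_{j=1}^N(x+a(y_j)).
\]
Multiply by $e^{-(1-\beta)|J|}=\prod_{j=1}^Ne^{-(1-\beta)y_j}$ and sum over $J$. This gives
\[
\Sigma(\beta,\psi)^{1/N}\le\max_{0\le y\le1}(x+a(y))e^{-(1-\beta)y}.
\]

Finally, put $v:=y-\delta\in[-1,1]$ and $b:=2\eta+2\psi(y)$. We have $1-(1+v)e^{-v}=v^2\int_0^1se^{-sv}\dif s\ge v^2/4$. Both for $x\le1$ and for $x>1$, therefore,
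\[
(x+y+b)e^{-y}\le e^V(1+v+b)e^{-v}\le e^V\Bigl(1-\frac{v^2}4+3b\Bigr)\le\exp\Bigl(V-\frac{v^2}4+3b\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subset}]
If $\tau=1$, then $\Phi(U)=0$, so assume $\tau<1$. Let $\nu$ be the law of $U$ tilted by $e^\Phi$, and let $H$ be its entropy relative to the original law. Then $\log\E e^\Phi=\E_\nu\Phi-H$.

Put $p_i:=\nu(i\in U\mid U\cap[i-1])$ and $B:=\{i:p_i<\tau/2\}$. For $p\le\tau$, the entropy of Bernoulli$(p)$ relative to Bernoulli$(\tau)$ is at least $(\tau-p)^2/(2\tau)$. The chain rule thus gives $H\ge\frac\tau8\E_\nu|B|$.

At most $8|B|/\delta$ indices $j$ satisfy $y_j(B)\ge\delta/8$. Every other $j$ with $y_j(J)\ge\delta/4$ satisfies
\[
\widehat y_j:=\sum_{i\in J}s_{ij}p_i\ge\tau\delta/16 .
\]
For $a\in[0,1]$ we have $1-p+pe^{-a}\le e^{-pa/2}$. Successive conditioning with $a=Ws_{ij}$ therefore yields
\[
\E_\nu\exp\bigl(W\widehat y_j/2-Wy_j(J\cap U)\bigr)\le1 .
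\]
Let $\kappa:=4\theta/\delta=\tau\delta/64\ge\theta$. By Markov's inequality, the event $\{\widehat y_j\ge\tau\delta/16,\ y_j(J\cap U)<\theta\}$ has $\nu$-probability at most $e^{-W\kappa}$. Altogether,
\[
\E_\nu\Phi\le\kappa\Bigl(\frac8\delta\E_\nu|B|+Ne^{-W\kappa}\Bigr)\le H+\frac NW.\qedhere
\]
\end{proof}

\end{document}
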